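# Packing Graphs Beyond the Bollobás–Eldridge–Catlin Bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every $\eta>0$ there is $c>0$ such that the following holds for all large $k_1,k_2$ with $k_1k_2\le n+1$. Let $G_1$ and $G_2$ be $n$-vertex graphs with $\Delta(G_i)\le(1+c)k_i$, and suppose that every vertex $v$ of $G_i$ satisfies $(\frac12+\eta)d(v)+(\frac12-\eta)\omega(v)\le k_i$, where $\omega(v)$ is the order of a largest clique containing $v$. Then $G_1$ and $G_2$ pack, unless they form one explicit parity obstruction. This is a packing version of the colouring theorems of Brooks and Reed. The bound $n+1$ and the coefficient $\frac12$ are best possible.

In particular, when $\Delta$ and $n/\Delta$ are large, minimum degree $(1-1/\Delta)n$ forces every connected spanning subgraph of maximum degree $\Delta$, and this is sharp. The special case $k_i=\Delta(G_i)+1$ is the Bollobás–Eldridge–Catlin conjecture for large degrees.

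## 1 Introduction

Finding degree conditions that force a given spanning subgraph is one of the oldest themes of extremal graph theory (see the survey [17]). The problem is well understood for subgraphs with small separators, and much less so for classes that contain expanders. For such classes it is convenient to use a symmetric language. Two $n$-vertex graphs *pack* if one is isomorphic to a subgraph of the complement of the other. Write $\Delta_i=\Delta(G_i)$. The basic result is due to Sauer and Spencer [23].

**Theorem 1.1 (Sauer–Spencer).** *Two $n$-vertex graphs with $2\Delta_1\Delta_2<n$ pack.*

Allen, Böttcher, Kohayakawa and Neve [2] recently transferred this theorem to subgraphs of sparse random graphs. As they point out, the correct degree condition was unknown even in the dense setting.

Bollobás and Eldridge [4] and Catlin [6] conjectured that $(\Delta_1+1)(\Delta_2+1)\le n+1$ suffices. When $G_2$ is a union of equal cliques, this is the Hajnal–Szemerédi theorem [12] on equitable colourings. The conjecture is known for $\Delta_1\le2$ [1, 3]. For large $n$ it is known when $\Delta_1=3$ [9], and when $G_1$ is bipartite of bounded degree [8]. Very recently, Lin and Yang [18] proved it for every fixed $\Delta_1$ and all $n\ge n_0(\Delta_1)$. They also record an announcement for large $n$ by Kun, which was not followed by a manuscript. When both degrees are at least $300$, Kaul, Kostochka and Yu [14] showed that $(\Delta_1+1)(\Delta_2+1)\le 3n/5+1$ suffices.

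In graph colouring, $\Delta+1$ is only the first in a series of bounds. Brooks [5] lowered it to $\Delta$ for $K_{\Delta+1}$-free graphs with $\Delta\ge3$. Reed [21] replaced it by a convex combination of $\Delta+1$ and the clique number, and conjectured that their average, rounded up, suffices. King [16] proposed a local form of this conjecture. An equitable version of Brooks' theorem was conjectured by Chen, Lih and Wu [7]. In this paper we prove bounds of this kind for packing two arbitrary graphs.

### 1.1 Our Results

Our first result shows that for connected graphs the right minimum degree is smaller than the value $(1-1/(\Delta+1))n$ given by the Bollobás–Eldridge–Catlin conjecture.

**Theorem 1.2.** *There is $\Delta_0$ such that for all $\Delta\ge\Delta_0$ and $n\ge\Delta_0\Delta$, every $n$-vertex graph $G$ with $\delta(G)\ge(1-1/\Delta)n$ contains every connected $n$-vertex graph $H$ with $\Delta(H)\le\Delta$.*

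This is sharp when $\Delta$ divides $n$. Indeed, $H$ may contain a $K_\Delta$-factor, and a slightly unbalanced complete $\Delta$-partite graph has none.

For the general result we need to describe an obstruction. In equitable colouring it is familiar from the work of Kierstead and Kostochka [15].

**Definition 1.3 (Parity pair).** Two $n$-vertex graphs form a *parity pair* for $(k_1,k_2)$ if $n=k_1k_2$ and, possibly after exchanging the indices $1$ and $2$, the following holds. The graph $G_2$ contains $k_1$ disjoint copies of $K_{k_2}$, and $G_1$ contains the disjoint union of $K_{s,2k_1-s}$ and $k_2-2$ copies of $K_{k_1}$, for some odd $s$.

A parity pair does not pack: each of the $k_1$ cliques would receive exactly two vertices of $K_{s,2k_1-s}$, both from the same side. Let $\omega(v)$ be the order of a largest clique containing $v$. Our main theorem is the following.

**Theorem 1.4.** *For every $0<\eta\le1/4$ there are $c>0$ and $k_0$ such that the following holds for all integers $k_1,k_2\ge k_0$ with $k_1k_2\le n+1$. Let $G_1,G_2$ be $n$-vertex graphs such that, for $i=1,2$, we have $\Delta(G_i)\le(1+c)k_i$ and*
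$$(\tfrac12+\eta)\,d(v)+(\tfrac12-\eta)\,\omega(v)\le k_i\qquad\text{for all }v\in V(G_i).\tag{1}$$
*Then $G_1$ and $G_2$ pack if and only if they do not form a parity pair for $(k_1,k_2)$.*

Theorem 1.2 follows by taking $G_1=H$, $G_2=\overline G$, $k_1=\Delta$ and $k_2=\lfloor n/\Delta\rfloor$. In a parity pair, $K_{\Delta,\Delta}$ would be a component of $H$. Other choices of $k_1,k_2$ give the following, where $\omega_i$ is the clique number of $G_i$.

**Corollary 1.5.** *There are $c>0$ and $\Delta_0$ such that two $n$-vertex graphs with $\Delta_1,\Delta_2\ge\Delta_0$ pack under each of the following conditions.*

1. *$\lceil(1-c)\Delta_1+c\omega_1\rceil\cdot\lceil(1-c)\Delta_2+c\omega_2\rceil<n$.*
2. *$\Delta_1\Delta_2<n$, and $G_i$ is $K_{\Delta_i+1}$-free for $i=1,2$.*
3. *$(\Delta_1+1)(\Delta_2+1)\le n+1$.*

In the third case there is no parity pair, because $\Delta(K_{s,2k-s})\ge k$. Together with [18], this case gives the Bollobás–Eldridge–Catlin conjecture for all large $n$. Our proofs do not use [18].

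We also obtain an equitable version of Reed's theorem. Suppose $G$ satisfies the hypotheses of Theorem 1.4 on $G_1$, with $k=k_1$. Then $G$ has an equitable $k$-colouring, unless it is spanned by one $K_{s,2k-s}$ with $s$ odd and disjoint copies of $K_k$. To see this, pad $G$ with copies of $K_k$ and at most one smaller clique, and pack it with $k$ equal cliques.

The bound $n+1$ is best possible, since $(k_2-1)K_{k_1}\cup K_{k_1-2}$ and $(k_1-1)K_{k_2}\cup K_{k_2-2}$ do not pack. The coefficient $\frac12$ is best possible too. Let $G_2=k_1K_{k_2}$. Let $G_1$ consist of $(k_2-2)K_{k_1}$, the join of $K_{k_1-s}$ with an independent set of size $2s+1$, and $k_1-s-1$ isolated vertices. These graphs do not pack, as the independent set has only $2s$ places available. Yet for any fixed negative $\eta>-1/2$ they satisfy (1) when $s$ is a large constant.

The proof uses the sparse–dense decomposition and the idea of repeated colours from Reed [21] and Molloy and Reed [20], the nibble of Rödl [22], and short switchings as in [14, 23]. The main new device is to fill a place in the packing just before it could become blocked. This lets us treat the dense parts of both graphs at once, with no loss in the bound.

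**Organisation.** Section 2 collects notation and tools. Section 3 proves a near-packing lemma. Section 4 outlines the proof of Theorem 1.4 and develops the lemmas for the dense parts. The proof itself is in Section 5.

## 2 Notation and Main Tools

We call $G_1$ *blue* and $G_2$ *red*. From now on the elements of $V(G_1)$ are *vertices* and those of $V(G_2)$ are *positions*. Definitions made for one colour apply to the other by symmetry.

A *cell* is a pair $(x,y)$ of a vertex and a position. The cell $(u,v)$ *blocks* $(x,y)$ if $ux$ and $vy$ are edges. Two cells *clash* if they block each other or share a coordinate. A *partial packing* is a set of cells, no two of which clash. Its uncovered vertices are *unplaced* and its uncovered positions are *holes*. We write $L_M(x,y)$ for the number of cells of $M$ blocking $(x,y)$, and $L_M(X,Y)$ for the sum over $X\times Y$.

We work with sequences of graphs whose degree bounds $a$ (blue) and $b$ (red) tend to infinity. The notation $o(1)$ refers to such a sequence and is uniform over vertices and sets. We fix a small absolute constant $\xi$, and constants
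$$\varepsilon\ll\theta\ll\xi,\eta .$$
Constants in $O(\cdot)$ and $\Omega(\cdot)$ may depend on $\theta,\xi,\eta$, but not on $\varepsilon$ unless indicated.

Let $\operatorname{def}(x)=a-d(x)$. A vertex $x$ is *$\delta$-sparse in $U$* if $N(x)\cap U$ spans at most $(1-\delta)a^2/2$ edges. It is *$\delta$-open in $U$* if $N(x)\cap U$ contains at least $\delta a^2$ ordered pairs of distinct non-adjacent vertices. We omit $U$ when it is the whole vertex set. Note that
$$\text{a vertex that is $\delta$-sparse in $U$ is $\tfrac\delta2$-open in $U$ or has at most $(1-\tfrac\delta5)a$ neighbours in $U$.}\tag{2}$$

**Lemma 2.1.** *Fix $\delta>0$ and consider a graph of maximum degree at most $a$.*

1. *If at most $\operatorname{def}(u)/2$ edges are added at each vertex $u$, then $\delta$-sparse vertices remain $\delta/4$-sparse.*
2. *Let $X$ be a set of $\delta$-sparse vertices with $|X|/a\to\infty$. One can add edges inside $X$, at most $\operatorname{def}(u)/4$ at each $u$, so that at least $|X|/4$ vertices of $X$ are $\delta^2/500$-open.*

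*Proof.* (1) Suppose $x$ is not $\delta/4$-sparse in the new graph. There we have $a\operatorname{def}(x)+\sum_{u\in N(x)}\operatorname{def}(u)<\delta a^2/4$. Deleting the new edges removes at most this many edges from the neighbourhood of $x$, so $x$ was not $\delta$-sparse.

(2) By (2), we may assume that half of $X$ has degree at most $(1-\delta/5)a$. Put $d=\lfloor\delta a/20\rfloor$. By averaging, we can cover $|X|/4$ of these vertices greedily by disjoint $2d$-sets, each spanning $o(a^2)$ edges. Add a $K_{d,d}$ on each set. ∎

We need the following stability version of the Hajnal–Szemerédi theorem.

**Theorem 2.2 (Gan, Han and Hu [11, Theorem 2.2]).** *For all $r\ge3$ and small $\gamma>0$ there is $\alpha>0$ such that the following holds for large $N$ divisible by $r$. If an $N$-vertex graph has minimum degree at least $(1-1/r-\alpha)N$, and every set of $N/r$ vertices spans at least $\gamma N^2$ edges, then it has a $K_r$-factor.*

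The next lemma is the total unimodularity of the union of two laminar families (see [24, Chapter 41]).

**Lemma 2.3.** *Given two laminar families of sets of entries of a real matrix, the matrix is a convex combination of integer matrices in which every entry, and the sum over every given set, is rounded up or down.*

### 2.1 Probabilistic Tools

Consider independent uniformly random injections whose domains and codomains are all disjoint. An *atom* $A$ is an event prescribing $|A|$ of their values.

**Lemma 2.4 (Local lemma for injections [13, 19]).** *Let $0<t\le1/2$. Suppose a family of atoms satisfies $\sum_{A\ni z}\mathbb P(A)e^{4t|A|}\le t$ for each element $z$ of a domain or codomain. Then with positive probability none of the atoms occurs.*

This is the lopsided local lemma with weights $\mathbb P(A)e^{4t|A|}$.

**Lemma 2.5.** *Let $d\le m$ and $d\to\infty$. Give independent random labels to $m$ elements, and consider functions of the labels with bounded differences $c_v$. Suppose they are of two kinds.*

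- *Local functions have $\sum c_v^2\le d^{-1/2}$. Each depends on $d^{O(1)}$ labels, and each label affects $d^{O(1)}$ of them.*
- *Global functions have $\sum c_v^2=O(1/m)$, and there are $m^{O(1)}$ of them.*

*Then for some labelling every function is within $d^{-1/10}$ of its mean.*

*Proof.* By the bounded differences inequality, a local function fails with probability at most $2e^{-2d^{0.3}}$. By the local lemma, none fails with probability at least $e^{-m/d}$. The probability that some global function fails is $e^{-\Omega(md^{-1/5})}$, which is smaller. ∎

We call such labellings, and their label classes, *typical*. They are used to split neighbourhoods, specified subsets of neighbourhoods, and large sets in the expected proportions.

Let $\mu$ be a measure on a finite set and let $\alpha>0$ be small. A family of functions $\lambda_s\ge0$ is *$\alpha$-light* if, for all $s$ and $e$,
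$$\lambda_s(e)\le\alpha,\qquad \sum_{s}\lambda_s(e)\le100,\qquad\sum_e\mu(e)\lambda_s(e)\le\alpha .$$
We write $\lambda_s(M)=\sum_{e\in M}\lambda_s(e)$.

**Lemma 2.6.** *For every $\alpha$-light family there are* test sets *$T_{s,r}$, of* rank *$r\ge\alpha^{-1/4}$, with the following properties. We have $\mu(T_{s,r})\le\sqrt\alpha\,r$, and $\lambda_s\ge r^{-2}$ on $T_{s,r}$. Each element lies in at most $r^3$ test sets of rank $r$. Finally, if $M$ is* safe, *meaning that $|M\cap T_{s,r}|\le r$ for all $s,r$, then $\lambda_s(M)\le4\alpha^{1/4}$ for all $s$.*

*Proof.* Order the elements by decreasing $\lambda_s$. Let $T_{s,r}$ be the longest initial segment of measure at most $\sqrt\alpha\,r$ on which $\lambda_s\ge r^{-2}$. Each element lies in at most $100r^2\le r^3$ sets of rank $r$.

If $M$ is safe, its $(r+1)$th element is outside $T_{s,r}$. Its weight is therefore at most $r^{-2}+\lambda_s^*(\sqrt\alpha\,r)$, where $\lambda_s^*$ is the decreasing rearrangement of $\lambda_s$. Summing gives
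$$\lambda_s(M)\le\alpha\lceil\alpha^{-1/4}\rceil+2\alpha^{1/4}+\sqrt\alpha\le4\alpha^{1/4}.\qquad∎$$

**Lemma 2.7 (Selection lemma).** *Suppose each of finitely many tasks has its own set of options, with the uniform measure $\mu$. Let some sets $Q$ of options be prohibited. Assume that for each task, the sum of $e^{2|Q|}\prod_{e\in Q}\mu(e)$ over the prohibited sets involving it is at most $1/4$. Given at most two light families, with small parameters, one can choose an option for each task so that no prohibited set is chosen and each $\alpha$-light family satisfies $\lambda_s\le4\alpha^{1/4}$ on the chosen set.*

*Proof.* Prohibit also all $(r+1)$-subsets of test sets of rank $r$. For each task and family this adds at most $\sum_r r^3e^{2r+2}(\sqrt\alpha\,r)^r/r!\le1/8$. Apply Lemma 2.4 with $t=1/2$. ∎

## 3 The Near-Packing Lemma

In this section $H_1,H_2$ are graphs on $m$-sets $V_1,V_2$, with degrees at most $a$ and $b$, where $m=(1+o(1))ab$. A set $W$ of positions is *even* if every position $y$ has $d(y)|W|/m+o(b)$ neighbours in $W$. We are given the following data.

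- One or two disjoint *blocks* $(U_k,W_k)$, where $W_k$ is even and $|U_k|=|W_k|+o(m)\ge\varepsilon^{1/100}m$. Put $U=\bigcup U_k$.
- A set of $o(m^2)$ *forbidden* cells. The other cells of $\bigcup U_k\times W_k$ are *admissible*.
- A possibly empty family $\lambda_{ij}$ on the admissible cells, which is $\varepsilon^{1/4}$-light for the measure $1/m$ per cell. We assume $\lambda_{ij}(x,y)\le\varphi_i(x)\psi_j(y)$ for non-negative functions with
$$\sum_i\varphi_i(x),\ \sum_j\psi_j(y)=O(1),\qquad\sum_x\varphi_i(x)=O(a),\qquad\sum_y\psi_j(y)=O(b).$$

A *unit at $(x,y)$* is a pair of non-clashing admissible cells that both block $(x,y)$. It is the analogue of a repeated colour in a neighbourhood. The *units of a vertex* $x$ are those at $(x,y)$ with $y\in W_1$, counted separately for each $y$. The *units of a position* $y$ are those at $(x,y)$ with $x\in V_1$, counted likewise. Let $\operatorname{rich}(z)$ be the number of units of $z$ divided by $m^3$.

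**Lemma 3.1 (Near-packing lemma).** *There is an absolute constant $\kappa>0$ such that the following holds for small $\varepsilon$. There are a partial packing $M$ of admissible cells and even sets $U'\subseteq V_1$ and $W'\subseteq W_1$, where $U'$ contains half of $V_1$ and of $U$, and $W'$ half of $W_1$, up to $o(m)$. Let $\Phi$ consist of the cells of $M$ that meet neither $U'$ nor $W'$, and put*
$$\operatorname{sav}(x)=|\{y\in W':L_\Phi(x,y)\ge2\}|,\qquad\operatorname{sav}(y)=|\{x\in U':L_\Phi(x,y)\ge2\}|.$$

- **(N1)** *$M$ covers all but $\varepsilon^{20}m$ vertices of $U$, and $\lambda_{ij}(M)\le\varepsilon^{1/20}$ for all $i,j$.*
- **(N2)** *If all vertices of $X$ are $\delta$-sparse in $U$, and $Y\subseteq V_2$, then at least $\kappa\delta|X||Y|-\varepsilon^{20}m^2$ cells of $X\times Y$ are not blocked by $M$.*
- **(N3)** *Every $z\in V_1\cup V_2$ with $\operatorname{rich}(z)\ge\varepsilon^4$ has $\operatorname{sav}(z)\ge\varepsilon^{500}m$. Apart from at most $\varepsilon^{1000}m$* exceptional *elements, every $z$ has $\operatorname{sav}(z)\ge(\kappa\operatorname{rich}(z)-\varepsilon^{20})m$.*

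We first show how to create savings at every vertex. Test sets and safety refer to the family $\lambda_{ij}$.

**Lemma 3.2.** *Fix $\beta>0$, a set $E$ of admissible cells and a set $W\subseteq V_2$. Suppose each $x\in X$ has at least $\beta m^3$ units in $E$ at cells $(x,y)$ with $y\in W$. Then there is a safe partial packing $\Psi\subseteq E$ such that each $x\in X$ has at least $10^{-6}\beta m$ positions $y\in W$ with $L_\Psi(x,y)\ge2$.*

*Proof.* Let $\pi$ be a uniformly random injection from $V_1$ into a set of size $200m$ containing $V_2$. Call $(u,v)\in E$ *sampled* if $\pi(u)=v$. Any $t$ cells are all sampled with probability at most $(199m)^{-t}$. Let $\Psi$ consist of the sampled cells that are not blocked by a sampled cell and lie in no test set with more sampled cells than its rank.

Put $K=\lceil\log^2a\rceil$. Call a quantity *negligible* if it is smaller than every fixed power of $1/a$.

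Fix $x\in X$. Let $Z\ge\beta m/200^2$ be the expected number of its given units with both cells sampled. Such a unit at $(x,y)$ is *clean* if no third sampled cell blocks $(x,y)$. A *certificate* against it is either a sampled cell blocking one of its cells, or $r-1$ further sampled cells lying with one of its cells in a test set of rank $r\le K$. Let $B_x$ be the event that fewer than $Z/4$ clean units have no certificate. We claim that $\mathbb P(B_x)$ is negligible, even after conditioning on one value of $\pi$.

The number of clean units has mean at least $0.9Z$. It depends on at most $a$ values of $\pi$, and changing one alters it by $O(b)$. By Azuma's inequality it is at least $3Z/4$, except with negligible probability.

By a first moment bound, the following also hold except with negligible probability:

- no sampled cell blocks more than $K$ sampled cells of $N(x)\times V_2$;
- no test set of rank at most $K$ that contains a sampled cell of $N(x)\times V_2$ contains more than $2K$ sampled cells.

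In that case each sampled cell occurs in $O(K^5b)$ clean units or their certificates. Suppose $Z/2$ clean units have certificates. Then there are at least $(Z/3)^K$ sequences of $K$ units with certificates that are pairwise disjoint and avoid the conditioned cell. (Counting disjoint families is an idea of Erdős and Tetali [10].) For one unit, the sum of $(199m)^{-|C|}$ over all possible certificates $C$ is at most
$$\frac{2ab}{199m}+2\sum_{r\ge\varepsilon^{-1/16}}r^3\frac{(\varepsilon^{1/8}r)^{r-1}}{(r-1)!}\le\frac1{90}.$$
So the expected number of such sequences is at most $(Z/80)^K$. Markov's inequality proves the claim.

On a test set of rank $r$ for $\lambda_{ij}$ we have $\varphi_i=\Omega(r^{-2})$. Hence a vertex shares test sets of rank at most $K$ with $O(K^4a)$ others. Thus $B_x$ is determined by at most $a^3$ values of $\pi$, and each value is used by at most $a^3$ events. Split each $B_x$ into atoms on these values. Add as atoms all $(r+1)$-subsets of test sets of rank $r>K$.

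For $t=a^{-3}$, all sums in Lemma 2.4 are negligible. At elements of the codomain this uses the conditional form of the claim. An injection avoiding all the atoms gives the required $\Psi$. ∎

*Proof of Lemma 3.1.* The proof has three steps.

#### Savings for every element

Label $V_2$ and then $V_1$ with $0,1,2,3$, where the first three labels have probabilities $1/2$, $\varepsilon^{100}$ and $\varepsilon^{21}$. Let $U'$ and $W'$ be the classes of $0$ in $V_1$ and $W_1$.

Choose the labellings to be typical for blocks, for neighbourhoods and their intersections with blocks, and for the number of units of each element with prescribed labels. Divided by $m^3$, this last number is a local function of the labels on the element's own side and a global function of the labels on the other side. So Lemma 2.5 applies in both steps.

If a partial packing uses only labels of total probability $\gamma$, then its cells clash with at most $4\gamma m^3$ units of any element. Indeed, for a vertex $x$, it clashes with at most $(3\gamma+o(1))am$ cells of $N(x)\times V_2$, and each lies in at most $ab^2$ units of $x$.

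Apply Lemma 3.2 to the admissible cells with both labels $1$, the set $W'$, and the vertices with $\operatorname{rich}\ge\varepsilon^4$. This gives $\Psi_1$. Apply it again with the colours exchanged, to $U'$ and the admissible cells with both labels $2$ that do not clash with $\Psi_1$. This gives $\Psi_2$. Both times $\beta\ge\varepsilon^{405}$, so $\Psi=\Psi_1\cup\Psi_2$ ensures the first part of (N3).

#### The nibble

For now we ignore $\Psi$, safety and forbidden cells.

In round $0$, sample each cell of $U_k\times W_k$ independently with probability $1/(20|W_k|)$. The cells clashing with a given one have total probability at most $1/5$. We *choose* a sampled cell if no clashing cell is sampled and an independent coin succeeds. The coins are set so that each sampled cell is chosen with probability exactly $1/2$. Later rounds also sample cells independently, with probabilities $O_\varepsilon(1/m)$.

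**Claim 3.3.** *In any round, let $f(x,y)$ be determined by the sampled cells in $N(x)\times N(y)$, their coins, and the sampled cells clashing with them. Suppose $|f(x,y)|$ is at most the number of sampled cells in $N(x)\times N(y)$. Then with high probability $\sum_{X\times Y}(f-\mathbb Ef)=o(m^2)$ for all $X,Y$.*

*Proof.* Let $g=f-\mathbb Ef$. The sum is at most $m\,(\operatorname{tr}(gg^{\mathsf T})^2)^{1/4}$. So it suffices to show that $\mathbb E\,g(x,y)g(x,y')g(x',y)g(x',y')=o(1)$ for uniformly random $x,x',y,y'$.

Compute $f(x,y)$ by inspecting $N(x)\times N(y)$, and then all cells that clash with a sampled cell found there. The number of sampled cells seen has bounded moments. If one of $x,y$ is fixed and the other is random, then any fixed cell is inspected with probability $O_\varepsilon((a+b)/m)=o(1)$.

Run the first of the four inspections on one sample, and the other three on an independent sample. With probability $1-o(1)$, no cell inspected in both runs is sampled in either. Hence $g(x,y)$ is independent of the other three factors, up to an error $o(1)$ in total variation on average. It has mean zero, and all moments are bounded. ∎

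Put $h=\varepsilon^{100}$ and $u_t=\frac{39}{40}e^{-h(t-1)}$. Before round $t\ge1$ we have *live* sets $U_k^t,W_k^t$. For $t=1$ they are the block elements not covered by chosen cells. Let $L_t$ count blocking by the cells chosen so far, and let $d(Y)$ be the degree sum of $Y$. We maintain the following with high probability.

- **(I1)** $|U_k^t|=(u_t+o(1))|U_k|$, and all but $o(m)$ vertices $x$ have $u_td(x,U_k)+o(a)$ neighbours in $U_k^t$. The same holds for positions.
- **(I2)** $L_t(X,Y)\le(1+h)(1-u_t)\,\frac{d(Y)}m\sum_{x\in X}d(x,U)+o(m^2)$ for all $X,Y$.

For $t=1$, (I2) follows from Claim 3.3 and evenness. Property (I1) follows from Chebyshev's inequality. Indeed, for two distinct vertices at random positions, the sets of clashing cells share $o(m)$ cells on average, so the events that they are covered have covariance $o(1)$.

Stop when $u_t<\varepsilon^{21}$. Until then, (I2) shows that every $X\times Y$ has at least $u_t|X||Y|/2-o(m^2)$ unblocked cells. Apply Szemerédi's regularity lemma to the unblocked cells of $U_k^t\times W_k^t$, with parameter tending to zero slowly. Give each unblocked cell in a regular pair the reciprocal of the density of that pair as its weight. We obtain weights $0\le w\le3/u_t$, supported on unblocked cells, with
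$$w(X\times Y)=|X||Y|+o(m^2)\qquad\text{for all }X\subseteq U_k^t,\ Y\subseteq W_k^t.$$

In round $t$, choose each such cell independently with probability $hw/|W_k^t|$. Remove from the live sets all elements of chosen cells. Remove also the $o(m)$ elements whose cells do not have total probability $(1+o(1))h$.

Chebyshev's inequality gives (I1). By Claim 3.3, (I1) and evenness, $L_t(X,Y)$ increases by $hu_t\frac{d(Y)}m\sum_Xd(x,U)+o(m^2)$. This gives (I2), since $hu_t\le(1+h)(u_t-u_{t+1})$.

We also need that any $s\le\sqrt m+1$ cells with distinct coordinates are all chosen with probability at most
$$(\Lambda/m)^s,\qquad\text{where }\Lambda=\varepsilon^{-1/50}.\tag{3}$$
In round $t$ a live cell is chosen with probability at most $4h/(u_t^2\varepsilon^{1/100}m)$. Given which of our cells are chosen in that round, any $j$ others keep both coordinates live with probability at most $e^{-(2h-o(1))j}$. Sum over the rounds in which the cells are chosen. The factors $u_t^2$ cancel, and there are at most $22h^{-1}\log(1/\varepsilon)$ rounds. This gives (3).

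#### Cleaning

Delete the chosen cells that are forbidden, clash with $\Psi$, or clash with another cell of the same round. By (3) and the choice of $h$, the expected number is $O(\Lambda\varepsilon^{21}m)$.

Then delete all cells in test sets that contain more remaining cells than their rank. Consider a cell in such a set of rank $r$, and put $s=\min(r,\lfloor\sqrt m\rfloor)$. The set contains at least $\binom rs$ further $s$-sets of remaining cells. By (3), the expected number of cells deleted at this step is at most
$$\Lambda m\sum_{\varepsilon^{-1/16}\le r\le m}r^3(e\Lambda\varepsilon^{1/8})^{\min(r,\lfloor\sqrt m\rfloor)}\le\varepsilon^{1100}m .$$
Fix an outcome in which both numbers are at most ten times these bounds and all the high-probability events used in this proof hold. Let $M$ consist of $\Psi$ and the surviving cells. It is a union of three safe sets, so (N1) holds.

For (N2), the number of unblocked cells equals $\sum_{X\times Y}(1-L+(L-1)_+)$. By (I2), it suffices to consider positions of degree at least $b/2$ and, using (2), vertices that are $\delta/2$-open in $U$. For such $x,y$, round $0$ chooses two cells blocking $(x,y)$ with probability at least an absolute constant times $\delta$. Now apply Claim 3.3 and (I2). Deletions only unblock cells, and $\Psi$ blocks at most $2\varepsilon^{21}m^2$ cells.

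For (N3), consider an element $z$. At least $(\operatorname{rich}(z)/40-5\varepsilon^{21})m^3$ of its units avoid the label $0$, do not clash with $\Psi$, and would count towards $\operatorname{sav}(z)$. Take one, at $(x,y)$ say. With probability at least an absolute constant times $m^{-2}$, its cells are the only sampled cells blocking $(x,y)$ in round $0$ and both are chosen. By Claim 3.3, all but $o(m)$ elements therefore have the required savings before the last deletion, with $\varepsilon^{21}m$ to spare. That deletion reduces the sum of all savings by $O(\varepsilon^{1100}m^2)$. This proves (N3). ∎

### 3.1 Repairs

The savings are permanent. Let $M'\supseteq\Phi$ be any partial packing. By evenness, a vertex $x$ with $t$ placed neighbours has at least
$$(1-t/a)|W'|+\operatorname{sav}(x)-o(m)\tag{4}$$
unblocked positions in $W'$. If the vertices placed on $N(y)$ have degree sum $T$, then the position $y$ has at least
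$$(m-T)/2+\operatorname{sav}(y)-o(m)\tag{5}$$
unblocked vertices in $U'$.

Given an unplaced vertex $x$ and a hole $y$, we use three *repairs*. None of them changes $\Phi$.

- **(R1)** If $x$ is exceptional, put it on an unblocked position in $W'$ that is a hole or holds a non-exceptional vertex. That vertex becomes unplaced.
- **(R2)** If $y$ is exceptional, move to it an unblocked vertex of $U'$ that is unplaced or sits on a non-exceptional position.
- **(R3)** Otherwise, find $(x_1,y_1),(x_2,y_2)\in M'$ with $y_1\in W'$ and $x_2\in U'$, and replace them by $(x,y_1),(x_1,y_2),(x_2,y)$.

Repairs (R1) and (R2) are possible whenever there are $\varepsilon^{501}m$ unblocked choices.

For (R3), suppose there are $\gamma m$ choices of $y_1$, unblocked for $x$, whose occupant is $\delta$-sparse in $U$. Suppose there are also $\gamma m$ placed choices of $x_2$ unblocked for $y$. By (N2), a suitable unblocked cell $(x_1,y_2)$ exists provided that
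$$\kappa\delta\gamma^2\ge4\varepsilon^{20},\quad\text{and at most }\kappa\delta\gamma^2m^2/2\text{ cells of }U\times V_2\text{ have become unavailable since }M.\tag{6}$$
Only $o(m^2)$ choices make the three new cells clash with each other.

Each repair lowers the number of holes, or keeps it and lowers the number of exceptional uncovered elements. No repair raises the latter. So the number of repairs is at most three times the initial number of holes.

## 4 Proof Sketch and Key Lemmas

Suppose first that both graphs are disjoint unions of cliques. Call the blue cliques *rows* and the red ones *columns*. A packing is then a $0/1$ matrix whose line sums are the clique sizes. It can be obtained by rounding a matrix of rank one, and this is where $k_1k_2\le n+1$ is used.

In general, each graph consists of near-cliques and sparse vertices. If both graphs have many sparse vertices, then Lemma 3.1 and repairs give a packing. If neither does, we place the sparse vertices in the columns, and fill the sparse positions from the rows, in exactly the numbers prescribed by the rounded matrix. We then fill the grid by random permutations.

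The danger is that the sparse vertices placed in one column may together dominate a row. To prevent this, as soon as a small part of a row is blocked in a column, we place one vertex of that row there. These *witnesses* are few, and the edges that make them necessary leave enough spare degree to pay for them. The case where only one graph has many sparse vertices combines the two arguments.

From now on $G_1,G_2$ satisfy (1), their degrees are at most $a=(1+o(1))k_1$ and $b=(1+o(1))k_2$, and $n=(1+o(1))ab$.

**Lemma 4.1 (Decomposition).** *The graph $G_1$ has disjoint vertex sets $R_i$, called* rows, *each with $D_i$ disjoint non-edges, called* doubles, *such that the following holds. Put $f_i=k_1-|R_i|+D_i$.*

- **(K1)** *A vertex has more than $(1-\xi)a$ neighbours in $R_i$ if and only if it lies in $R_i$.*
- **(K2)** *We have $0\le f_i\le\varepsilon a$. Both $D_i$ and the average number of neighbours outside $R_i$ of a vertex in $R_i$ are $O(f_i+1)$. If $D_i=0$, then $R_i$ is a clique.*
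- **(K3)** *For some $C=C(\xi)$ and each fixed $\delta\le\varepsilon/C$, every vertex that is not $\delta$-sparse lies in a row with $f_i\le C\delta a$.*
- **(K4)** *Each row contains $O(\varepsilon a/\delta)$ vertices that are $\delta$-sparse.*

*Proof.* Call $K$ a *$\gamma$-clump* if it satisfies (K1), has at most $(1+\gamma)a$ vertices, and spans at least $(1-\gamma)a^2/2$ edges. At most $2\gamma a^2$ edges leave it. Let the rows be a maximal family of disjoint $(\varepsilon/20)$-clumps. Property (K4) follows by averaging.

For (K2), let $K$ be a $\gamma$-clump with $\gamma\le\varepsilon/20$. Let $e$ be its average external degree and $\nu$ the matching number of its complement. Take
$$D=\min\{\nu,\ \lfloor2(|K|-k_1)_++2e\rfloor+1\}$$
doubles. Then $f=k_1-|K|+D\le20\gamma a$. If the minimum is attained by the second term, then $f\ge D/2\ge e$, as required.

Otherwise $D=\nu=O(\gamma a)$. By the Tutte–Berge formula, there is $T\subseteq K$ whose removal leaves $|K|-2\nu+|T|$ odd components in the complement of $K$. All but $3\nu$ vertices of $K$ form singleton components. Let $v$ be a singleton with $e_v$ external neighbours and $\alpha_v$ non-neighbours in $T$. Then
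$$d(v)=|K|-1-\alpha_v+e_v,\qquad\omega(v)\ge|K|-2\nu+|T|.$$
Substituting into (1) gives
$$2f\ge4\eta\nu+(1+2\eta)(e_v-\alpha_v-1)+(1-2\eta)|T|.$$
By (K1), the average of $\alpha_v$ over the singletons is at most $3\xi|T|$. Hence $2f+1+2\eta\ge4\eta\nu+\bar e$, where $\bar e$ is the average of $e_v$. So the integer $f$ is non-negative, and $\nu,\bar e=O(f+1)$. The other vertices add $O(\nu)$ to the average external degree. This proves (K2).

For (K3), let $x$ not be $\delta$-sparse, and put $N=N(x)$. Let $N^-$ consist of the vertices of $N$ with at least $(1-\xi/2)a$ neighbours in $N$. Let $N^+$ consist of $N$ and all vertices with at least $a/2$ neighbours in $N$. Then $|N^+\setminus N^-|\le4\delta a/\xi$.

Start with $N^-$, and repeatedly add a vertex with more than $(1-\xi)a$ neighbours in the current set. We stay inside $N^+$ and obtain an $O(\delta)$-clump $K$. By maximality, $K$ meets a row $R$. A common vertex shows that $|K\cap R|\ge(1-2\xi)a$. So each vertex of $K\setminus R$ has at least $a/2$ neighbours in $R$, whence $|K\setminus R|\le\varepsilon a$. Now (K1) gives $N^-\cup\{x\}\subseteq R\subseteq N^+$. Thus $R$ is itself an $O(\delta)$-clump. ∎

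The rows of $G_2$ are called *columns* and are denoted by $C_j$, with $g_j$ in place of $f_i$.

The *core* of a row consists of its vertices that lie in no double and have external degree at most $\xi^{-2}$ times the average. It has at least $(1-2\xi^2)a$ vertices, each of external degree $O(f_i+1)$.

Choose disjoint typical sets $A,A'$ of vertices, of densities $\xi$ and $\rho_1$, and disjoint typical sets $B,B'$ of positions, of densities $\xi$ and $\rho_2$. Here $\rho_1,\rho_2\ge\min(a,b)^{-1/20}$ will be specified later. Let $A_i,A_i',B_j,B_j'$ be their intersections with the cores.

Put $\varphi_i(x)=1$ for $x\in R_i$. For other $x$, let $\varphi_i(x)$ be the largest of the densities of $N(x)$ in the core of $R_i$, in $A_i$ and in $A_i'$. Define $\psi_j$ for columns in the same way. If $x$ has $t$ neighbours in the cores of rows not containing it, then (K1), (K2) and typicality give
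$$\varphi_i(x)\le1-0.9\xi\ \ (x\notin R_i),\qquad\sum_{i:\,x\notin R_i}\varphi_i(x)\le\frac{4t}a+o(1),\tag{7}$$
$$\sum_{x\notin R_i}\varphi_i(x)=O(f_i+1),\qquad\sum_{x\in A'\setminus R_i}\varphi_i(x)=O(\varepsilon\rho_1a).\tag{8}$$

The *slot* $ij$ is the set of cells $R_i\times C_j$. A cell $(x,y)$ outside this slot puts *load* $\varphi_i(x)\psi_j(y)$ on it, and cells inside put no load on it. Until we tidy the slots in Section 5, two cells in the same slot are not regarded as blocking each other. Thus the load on a slot bounds the blocked proportion of $A_i\times B_j'$, of $A_i'\times B_j$, and of the product of the two cores.

**Lemma 4.2 (Witness lemma).** *Consider a partial packing and a set $\mathcal S$ of slots, each of load at most $1-\xi/3$. Suppose that in each row, the slots of $\mathcal S$ and the used vertices of $A_i$ together number at most $\theta|A_i|$, and likewise for each column and $B_j'$. Let a further proportion at most $\theta$ of each $B_j'$ be excluded. Then one can add a cell of $A_i\times B_j'$, called a* witness, *for each $ij\in\mathcal S$, so that we keep a partial packing and no load rises by more than $\theta$.*

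*Proof.* The options for $ij$ are the cells of $A_i\times B_j'$ that are unblocked and use no used or excluded element. They form a proportion at least $\xi/4$. Prohibit clashing pairs.

A given option shares a coordinate with options of other tasks of total measure at most $8\theta/\xi$. By (7), its loads on other slots sum to $O(\varepsilon)$, so it blocks options of total measure $O(\varepsilon)$. By (8), the expected new load on any slot is at most
$$\tfrac4\xi\bigl((1+O(\varepsilon))^2-1\bigr)=O(\varepsilon).$$
So the loads are $O(\varepsilon)$-light, and Lemma 2.7 applies. ∎

We add cells in *phases*. In a blue phase, part of the load created during the phase is declared *active*. This includes all load from the witnesses of the phase. To *settle* means to do the following.

1. Repeatedly delete witnesses of this phase whose slots have active load at most $\theta$.
2. Repeatedly apply Lemma 4.2 to the slots that have no witness and have active load above $\theta$.

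In all our applications, a slot without a witness will have load at most $1-\xi/2$ before settling. Every slot without a witness from an earlier phase will have inactive load at most $1-\xi/2$. This ensures the load hypothesis of Lemma 4.2 throughout.

To ensure its other hypothesis, we shall observe three rules:

- row vertices are placed only on core positions;
- each column receives at most $\varepsilon^{1/4}\rho_2b$ cells of the phase other than witnesses;
- either all positions used lie in $B'$, or $\rho_2\ge\theta$.

By (7) and (8), the phase then puts total load $O(\varepsilon a)$ on the slots of a row, and $O(\varepsilon^{1/4}\rho_2b)$ on those of a column. The numbers of slots needing witnesses obey the same bounds. Red phases are symmetric, with witnesses in $A_i'\times B_j$.

The next lemma fills the grid.

**Lemma 4.3 (Filling lemma).** *Consider a partial packing in which each row has $O(\varepsilon a)$ placed vertices. Call some slots* vacant. *Suppose that vacant slots contain no cell and have load at most $4\theta$, and that each row has as many vacant slots as unplaced vertices. Let $z\ge\sqrt\theta$, and let $F_j\subseteq C_j$ be sets of holes such that:*

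- *$|F_j|$ is at least $zb/2$ and at least the number of vacant slots in column $j$;*
- *every position has at most $2zb$ neighbours in $\bigcup F_j$;*
- *every position in $F_j$ has at most $\xi zb$ neighbours outside $C_j$, and at most $\xi|F_j|$ of these positions are outside the core.*

*Then all unplaced row vertices can be added to the packing, one in each vacant slot, using positions in $\bigcup F_j$.*

*Proof.* For each row, take a random bijection from its vacant slots to its unplaced vertices. For each column, take a random injection from its vacant slots to $F_j$. Each cell arises with probability at most $4/(zab)$. The atoms say that a blocked cell arises, or that two cells blocking each other arise. They have size at most $4$. By Lemma 2.4, it suffices to bound their total probability at each element by an absolute constant times $\xi$.

A possible cell blocks at most $\xi a\cdot2zb+a\cdot\xi zb$ possible cells in other slots. These have total probability at most $12\xi$, which deals with atoms of the second kind.

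For the first kind there are three sorts of element.

- At a slot, the load bounds the blocked proportion of the product of the cores. This contributes at most $20\theta/z$. Elements outside the cores contribute at most $2\xi$.
- A vertex has at most $2\xi a$ placed neighbours, which contribute at most $16\xi$.
- At $y\in F_j$, cells outside $C_j$ contribute at most $4\xi$. Cells in $C_j$ block at most $(5\theta+3\xi^2)a$ vertices for each vacant slot of the column. There are at most $|F_j|$ such slots, so they contribute at most $\xi$. ∎

Finally we round the matrix. Let $S_1$ consist of the vertices outside the rows, together with the blue doubles, each counted as one element. Define $S_2$ likewise. Then
$$\sum_i(k_1-f_i)=n-|S_1|,\qquad\sum_j(k_2-g_j)=n-|S_2|.$$
A *pattern* declares each slot *full* or *empty*. The *quota* $\ell_j$ of column $j$ is $k_2-g_j$ minus its number of full slots, and quotas of rows are defined likewise. We require that all quotas are non-negative and $\sum\ell_j=|S_1|$. The row quotas then sum to $|S_2|$.

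Call a row *firm* if $f_i\le\zeta_1a$, and a column firm if $g_j\le\zeta_2b$. Call the pair of graphs *grid-like* if $\zeta_1,\zeta_2=o(1)$ can be chosen so that all but $o(n)$ vertices and positions lie in firm rows and columns, $|S_1|=o(\zeta_2n)$ and $|S_2|=o(\zeta_1n)$. There are then $p=(1+o(1))b$ rows and $q=(1+o(1))a$ columns.

After passing to a subsequence, the blue graph is of one of three types.

- **Large:** $\sigma=|S_1|/a\to\infty$.
- **Loose:** $|S_1|=O_\varepsilon(a)$ and $\sum f_i/a\to\infty$. Choose an integer $\sigma\to\infty$ with $\sigma a=o(\sum f_i)$.
- **Tight:** $|S_1|/a$ tends to a finite limit $\sigma$, and $\sum f_i=O_\varepsilon(a)$.

In the tight case, $\sum_t2^{-t}|\{i:f_i>2^{-t}a\}|\le2\sum f_i/a$ is bounded. So, along a subsequence, we can fix $\varepsilon'=2^{-t}$ and discard all rows with $f_i>\varepsilon'a$, in such a way that the new value of $\sigma$ satisfies
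$$\varepsilon'(\sigma+2)\le\varepsilon.\tag{9}$$
We do this before choosing $A$ and $A'$. By (K3), vertices outside the rows are still $\Omega(\varepsilon')$-sparse. In the other two cases put $\varepsilon'=\varepsilon$. The same applies to red.

**Lemma 4.4 (Pattern lemma).** *Suppose the graphs are grid-like and $k_1k_2\le n+1$. If blue is loose, prescribe any non-negative integer column quotas that are $O_\varepsilon(\sigma)$ and sum to $|S_1|$, and likewise for red. Then there is a pattern with these quotas and with the following properties, for both colours.*

- **(P1)** *Column $j$ has at least $g_j/2-1$ empty slots in firm rows. Row $i$ has at most $f_i+o(a)$ empty slots.*
- **(P2)** *If blue is not loose, columns that are not firm have quota $0$. If blue is large, firm columns have quota $(1+o(1))\sigma$.*
- **(P3)** *If blue is tight, all quotas are at most $\lfloor\sigma\rfloor+1$. If $\sigma$ is not an integer, firm quotas are at least $\lfloor\sigma\rfloor$. If it is an integer, they are at least $\sigma-1$, and all but $o(a)$ equal $\sigma$.*

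*Proof.* Put $r_i=k_1-f_i$, $c_j=k_2-g_j$, $R=\sum r_i$, $C=\sum c_j$ and $\gamma=1/(n+1)$. Add two rows, named $S_1$ and $*$, and two columns, named $S_2$ and $*$. Consider the matrix
$$\begin{array}{c|ccc}&j&S_2&*\\\hline i&x_{ij}&|S_2|r_i/R&(1-\gamma)r_i/R\\S_1&|S_1|c_j/C&0&0\\ *&(1-\gamma)c_j/C&0&\gamma\end{array}\qquad x_{ij}=(R+C-n-1+\gamma)\frac{r_ic_j}{RC}.$$
Its row sums are $r_i,|S_1|,1$ and its column sums are $c_j,|S_2|,1$. Since $(n+1-R)(n+1-C)\ge1$, we have
$$\frac12\le x_{ij}\le\frac{r_ic_j}{n+1}\le1-\max\Bigl(\frac{f_i}{k_1},\frac{g_j}{k_2}\Bigr).$$

Suppose $\sum_js_j=0$ and $\pi$ is a probability vector on the rows. Adding $s_j$ to the entry $(S_1,j)$ and subtracting $s_j\pi_i$ from $x_{ij}$ preserves all line sums. If blue is loose, use $\pi_i=f_i/\sum f_{i'}$ to reach the prescribed quotas. Otherwise, use the uniform vector on firm rows to spread the entries of non-firm columns evenly over the firm ones. Do the same for red. Each $x_{ij}$ falls by $o(1)$ at most, and rises by $o(f_i/a+g_j/b)$ at most.

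Apply Lemma 2.3 to the lines and their firm parts. For a tight colour with integer $\sigma$, include also the set of firm entries below $\sigma$ in its added line. As $\gamma>0$, some rounding has $(*,*)$ entry $1$. Its entries $ij$ form the required pattern. The second part of (P1) holds because row $i$ has $q-r_i+o(a)$ empty slots. ∎

A *shift* exchanges an empty slot $ij$ with a full slot $ij'$, where $j,j'$ are firm and $\ell_j\ge1$. It moves one unit of quota from $j$ to $j'$. It changes neither the row quotas nor the number of empty slots that a row has in firm columns.

## 5 Proof of Theorem 1.4

Suppose the theorem fails. Then there is a sequence of counterexamples with $c\to0$ and $k_1,k_2\to\infty$. Increase $k_2$ as far as $k_1k_2\le n+1$ allows. This creates no parity pair, since (1) bounds the clique number of $G_2$ by the old value of $k_2$. We are now in the setting of Section 4.

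Call a colour *scattered* if, for some fixed $\delta>0$, at least $\delta n$ of its vertices are $\delta$-sparse. After passing to a subsequence, a colour that is not scattered has $o(n)$ vertices that are $\delta$-sparse, for every fixed $\delta$. We find a packing in each of three cases.

### Both Colours Are Scattered

By Lemma 2.1, we may add edges so that each graph has $2\beta n$ vertices that are $\beta$-open, for a small fixed $\beta$. Choose $\varepsilon\ll\beta$. Let $U_1$ consist of $\beta n$ open blue vertices and $U_2$ of all other vertices. Let $W_1,W_2$ be a typical partition of the positions in the same proportions, splitting all sets $N(y)$ and $N(y)\setminus N(v)$ and the set of open positions.

Apply Lemma 3.1 with no forbidden cells and no weights. A vertex of degree at least $a/2$ has $\operatorname{rich}\ge\beta^6$, through the open positions in $W_1$. The same holds for a position of degree at least $b/2$, through the open vertices.

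By (4) and (5), every element always has $\varepsilon^{501}n$ unblocked choices, and every non-exceptional one has $\kappa\beta^7n$. We need $O(\varepsilon^{20}n)$ repairs, so (6) holds throughout. The repairs complete the packing.

### Placing the Sparse Vertices

The other two cases rely on the following claim.

**Claim 5.1.** *Suppose the graphs are grid-like and not a parity pair, and $\sigma=o(\rho_2b)$. Suppose that either nothing is placed, or $\rho_1=o(1)$ and the red version of this claim has been applied. Then there is a blue phase, using only positions in $B'$, with the following outcome.*

- *All of $S_1$ is placed. Each double lies in one slot, and no slot contains two doubles, of either colour.*
- *Every slot without a witness receives load at most $\theta$ in this phase. Every slot with a new witness receives more than $\theta$.*
- *If blue is loose, each column receives $O_\varepsilon(\sigma)$ elements of $S_1$. Otherwise, given a pattern as in Lemma 4.4, each column receives exactly its quota, after some shifts.*

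*Proof.* We first encode the constraints in an auxiliary graph, and then treat the types separately.

#### The auxiliary graph

Join two elements of $S_1$ if $G_1$ has an edge between them or they are doubles of the same row. If blue is loose, add isolated dummy elements to make the order $\sigma$ times the number of firm columns, and use the temporary quota $\sigma$ for each firm column.

This graph has maximum degree at most $a$, and doubles have degree at most $a/10$. A nearly complete neighbourhood therefore contains few doubles. By (K3), all elements are $\Omega(\varepsilon')$-sparse.

Extend $\varphi_i$ additively to doubles. By (7), we have $\sum_i\varphi_i(z)\le5\operatorname{def}(z)/a+o(1)$. Also, $z$ has at most $2\operatorname{def}(z)$ neighbours in cores.

Let $\varepsilon_1=C_1\varepsilon'$, where $C_1$ is large in terms of $\xi,\eta$. Call $z$ *heavy for row $i$* if $\varphi_i(z)\ge\varepsilon_1$ and $z$ is not a double of that row. For each row, list its heavy elements by decreasing $\varphi_i$, and make consecutive groups of $\lfloor\varepsilon_1a/24\rfloor$ into cliques. This adds at most $\operatorname{def}(z)/4$ edges at $z$.

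An independent set meets each group at most once. By (7) and (8), its heavy elements have total $\varphi_i$-weight at most
$$1-0.9\xi+O(\varepsilon'/\varepsilon_1)\le1-0.8\xi.\tag{10}$$

Unless blue is tight, apply also Lemma 2.1(2) to all elements. Call the resulting graph $H$. All its elements are $\Omega(\varepsilon')$-sparse. From now on $\operatorname{def}$ refers to $H$, so that
$$\sum_i\varphi_i(z)\le10\operatorname{def}(z)/a+o(1),\qquad z\text{ has at most }4\operatorname{def}(z)\text{ neighbours in cores.}\tag{11}$$

Each column will receive an independent set of $H$. The load on $ij$ from elements in column $j$ that are heavy for row $i$ is inactive, and is bounded by (10). All other load of the phase is active. An element on core positions of a firm column puts active load at most $\varepsilon_1$ on a slot of that column, and $o(1)$ on any other slot.

Split $B_j'$ into pairs, for each firm $j$. An element is placed on a pair. A double uses both positions and any other element uses the first. Two pairs are *adjacent* if they lie in the same column or $G_2$ has an edge between them. A pair is *forbidden* for $z$ if an earlier cell blocks this placement, or if $z$ is a double and the slot contains a red double. Then
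$$\begin{gathered}\text{each $z$ has $o(\rho_2n)$ forbidden pairs, and}\\\text{each pair in column $j$ is forbidden for $O(\varepsilon(g_j+1)a)$ elements.}\end{gathered}\tag{12}$$
The first bound holds because the earlier phase placed only vertices of $A'$. For the second, (8) shows that column $j$ has $O(g_j+1)$ earlier witnesses. So $O(g_j+1)$ earlier cells lie in the column or at external neighbours of the pair. Each holds a core vertex, which affects $O(\varepsilon a)$ elements of $S_1$.

#### Large and loose types

Let $m=|V(H)|=(1+o(1))a\sigma$. We choose a set $P$ with $\ell_j$ pairs from each column $j$, such that:

- each pair in $P$ has $o(\sigma)$ neighbours in $P$ outside its column;
- for each column $j$, the pairs of $P$ outside $C_j$ have total $\psi_j$-weight at most $\theta\sigma/2$;
- each $z$ has $o(m)$ forbidden pairs in $P$.

This follows from Lemma 2.7, with $\ell_j$ tasks for column $j$. The external neighbours of a pair have total measure $o(\sigma)$. We may therefore prohibit repeated pairs, and external stars with $\lceil\gamma\sigma\rceil$ leaves, where $\gamma\to0$ slowly. The weights $\psi_j/\sigma$ outside $C_j$ are $O(\varepsilon)$-light by (8). The indicators of forbidden pairs, divided by $m$, are $o(1)$-light by (12).

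When choosing witnesses, exclude the positions in $P$ and those adjacent to more than $\sigma$ pairs of $P$ outside their own column. This excludes a proportion at most $\theta$ of each $B_j'$. Each new witness is then adjacent to at most $3\sigma$ pairs of $P$.

Apply Lemma 3.1 to $H$ and the graph on $P$, whose degrees are $(1+o(1))\sigma$. Use one block, and the active loads as weights. These are $O(\varepsilon)$-light by (8) and the choice of $P$. By (N1), the resulting $M$ needs no witnesses. From now on we settle after every change.

Consider an unplaced $z$. By (2), either $\operatorname{def}(z)=\Omega(\varepsilon a)$ or $\operatorname{rich}(z)=\Omega(\varepsilon)$. By (11), at most $4\xi\operatorname{def}(z)+o(a)$ new witnesses hold a neighbour of $z$. By (4), the number of pairs in $W'$ that are neither forbidden nor blocked for $z$ is at least
$$\operatorname{def}(z)\sigma/4+\operatorname{sav}(z)-o(m).\tag{13}$$

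Let $h_j$ be the number of unused pairs of $P$ in column $j$. Call the column *deficient* if $h_j\ge1$ and $h_j>g_j/4-1$. Let $y$ be an unused pair in a deficient column, and let $Q$ be the sum of $\operatorname{def}$ over the elements in that column. By (5), the placed elements leave at least $(h_ja+Q)/2+\operatorname{sav}(y)-o(m)$ choices in $U'$ for $y$.

By (8) and (11), the column has $O(g_j+1+Q/a)+o(\sigma)$ witnesses. A further $O(g_j+1)$ sit at external neighbours of $y$. Each blocks $O(\varepsilon a)$ elements. Together with (12), this leaves at least
$$g_ja/10+\operatorname{sav}(y)-o(m)\tag{14}$$
choices for $y$. If $g_j\le\varepsilon^2\sigma$, then $\operatorname{rich}(y)=\Omega(\varepsilon^2)$. Indeed, $m/4$ elements are $\Omega(\varepsilon^2)$-open, and forbidden cells destroy only $O(\varepsilon^3m^3)$ units.

So (13) and (14) are always at least $\varepsilon^{501}m$, and at least $\varepsilon^4m$ for non-exceptional elements.

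If blue is large, perform repairs at holes of deficient columns until no column is deficient. In (R3), take the three new cells in distinct columns, which excludes $o(m^2)$ choices. There are $O(\varepsilon^{20}m)$ repairs. Each new witness lies in a slot with active load at least $\theta/2$ from cells outside $M$, and itself creates total load $O(\varepsilon)$. So there are always $O(\varepsilon^{20}m)$ new witnesses. Thus (6) holds, with $\delta=\Omega(\varepsilon)$ and $\gamma=\varepsilon^4/2$.

In both types, we now place the remaining elements of $S_1$ one at a time, outside $P$. By (4), at least $\operatorname{def}(z)+2\operatorname{sav}(z)/\sigma-o(a)$ firm columns contain no $H$-neighbour of $z$. Its placed $H$-neighbours block $o(\rho_2n)$ positions of $B'$ outside their own columns. It has at most $4\xi\operatorname{def}(z)+o(a)$ other placed neighbours, and each blocks at most $(1+o(1))\rho_2b$ positions of $B'$. Hence at least $\varepsilon^{501}a$ firm columns have a free pair that is neither blocked nor forbidden for $z$.

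If blue is large, there is a column $j$ whose quota is not yet met. It is not deficient, so (P1) provides an empty slot $ij$ in a firm row for each missing element. That row has $o(a)$ empty slots. Place $z$ in an available column $j'$ with $ij'$ full, and shift. If blue is loose, no shift is needed.

In either case, use the least occupied of the possible columns. Each column then receives $O_\varepsilon(\sigma)$ elements. Finally, remove the dummies, declare all load of the phase active, and settle.

#### Tight type

Say that column $j$ is *barred* for $z$ if more than half of its pairs are forbidden for $z$. By (12), each $z$ has $o(a)$ barred columns, and column $j$ is barred for $O(\varepsilon(g_j+1)a)$ elements. Outside a set of $o(a)$ *bad* columns, each firm column is barred for $o(a)$ elements.

It suffices to partition $H$ into independent sets whose sizes are the quotas, with no element in a column barred for it. Indeed, we can then choose the pairs by Lemma 2.7. Each option clashes with options of total measure $o(1)$. By (8) and (10), the loads on slots of other columns are $O(\varepsilon)$-light. By (9), the active load on a slot from its own column is $O(\varepsilon)$. So we can declare all load active and settle.

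Since $pk_1\ge n-|S_1|\ge k_1k_2-1-|S_1|$, a column with no empty slot has
$$\ell_j=k_2-g_j-p\le\sigma-g_j+o(1).\tag{15}$$
If $\sigma=0$, every column of quota $1$ therefore has an empty slot. We can shift each unit of quota to its own column, not barred for the corresponding element. So assume $\sigma>0$, and put $k=\lfloor\sigma\rfloor$.

Shift quota out of the bad columns as far as possible, into distinct columns of quota $k$ that are not bad. If $\sigma-k<1/2$, there are at least $a/3$ such targets, and we use empty slots in all rows. Otherwise there are still linearly many targets, and we use only firm rows. By (15) and (P1), every bad column ends with
$$\ell_j=0\qquad\text{or}\qquad\ell_j-1\le\sigma-(g_j+1)/6.$$

Call a firm column *special* if it is bad, or if $\sigma$ is an integer and its quota is not $\sigma$. There are $o(a)$ special columns, and we fill them first. The greedy algorithm works for bad columns by the last inequality, and for other quotas at most $k$.

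Suppose $\sigma=k$ and the quota is $k+1$. Take an independent $k$-set among the $(k-o(1))a$ usable elements. If it is maximal, each of its members has $(1-o(1))a$ private neighbours. Two of these are non-adjacent, by sparsity, and we exchange the member for them.

Let $t=(1+o(1))a$ be the number of remaining firm columns. If $\sigma$ is not an integer, add to the remaining graph a disjoint clique with one dummy for each column of quota $k$. This clique has $(k+1-\sigma+o(1))a$ vertices. We obtain a graph $H'$ on $rt$ vertices, where $r=\lceil\sigma\rceil$, in which all vertices are $\delta'$-sparse for a fixed $\delta'>0$.

We need a partition of $H'$ into independent $r$-sets. Given one, delete the dummies and assign the classes to columns of the right quota by Hall's theorem. This is possible because each size that occurs does so linearly often, while each class and each column excludes $o(a)$ partners.

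For $r=1$ the partition is trivial. For $r\ge3$, apply Theorem 2.2 to the complement of $H'$. A nearly complete $t$-set in $H'$ would contain a vertex that is not $\delta'$-sparse, so the hypothesis holds.

Let $r=2$, and suppose the complement of $H'$ has no perfect matching. By Tutte's theorem, deleting some set $T$ leaves at least $|T|+2$ odd components, which are completely joined in $H'$. Suppose there are at least three. The degree bound at a smallest component gives first $|T|\ge a/3$, and then $|T|\ge(1-o(1))a$. So $H'$ has a clique of order $(1-o(1))a$, a contradiction. Hence $H'$ has a spanning complete bipartite subgraph with odd sides $X,Y$, each of size $(1+o(1))a$. In particular there is no dummy clique, and $\sigma=2$.

Suppose some special class $Z$ has odd size, which is $1$ or $3$. Each element of $X$ has $o(a)$ neighbours in $X$, so we may choose this class inside $X$ instead. We may also choose it inside $Y$. If both choices fail, then $Z$ splits in the same way both times, into a part $Z_X$ on the side of $X$ and a part on the side of $Y$. The two failures say that $|X|-|Z|+|Z_X|$ and $|X|+|Z_X|$ are both odd, which is impossible.

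If no quota is odd, then no shift was made and every firm column has quota $2$. If some firm column has an empty slot, one shift creates odd quotas, and we are done as above.

So suppose no firm column has an empty slot, and let $q_0$ be their number. Then $q_0\le k_1-f_i$ for all $i$, and $p+2\le k_2$. Hence
$$k_1k_2-1\le n=2q_0+\sum_i(k_1-f_i)\le2q_0+(k_2-2)k_1 .$$
This forces $q_0=k_1$, all $f_i=0$, $p=k_2-2$, $n=k_1k_2$ and $S_2=\emptyset$. The columns have no doubles, so they are $k_1$ cliques of order $k_2$. Nothing was placed earlier, so we may take no column to be special, and then $H'=H$.

Every element of $H$ now has degree $(1-o(1))a$. So $H$ contains no double and no added edge. The rows are therefore cliques of order $k_1$, and the graphs form a parity pair. This was excluded, and the claim is proved. ∎

After applying the claim we *tidy* the slots. The *demand* of a slot is $1$ if it is full and $0$ if it is empty, plus $1$ if it contains a double.

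- At demand $2$, keep the double and delete any witness.
- At demand $1$, delete any double and keep any witness. If there is no witness, call the slot vacant.
- At demand $0$, delete any witness.

Each slot now contains at most one cell or one double. So we have a partial packing in the original sense.

### Neither Colour Is Scattered

By (K2) and (K3), the graphs are grid-like. Let $\rho_1=\rho_2\to0$ slowly. Apply Claim 5.1 to the loose colours. Take a pattern from Lemma 4.4 with the resulting quotas. Then apply Claim 5.1 to the remaining colours. The shifts for one colour preserve the properties of the pattern that are needed for the other. Now tidy the slots.

By the definition of quotas, $|R_i|$ is the number of full slots in row $i$, plus its quota, plus $D_i$. So each row has as many unplaced vertices as vacant slots. Likewise, each column has as many holes as vacant slots. Vacant slots have load at most $2\theta$. Lemma 4.3, with $z=1$ and $F_j$ the set of all holes in $C_j$, completes the packing.

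### Exactly One Colour Is Scattered

Say that blue is scattered, with parameter $\delta$. Choose
$$\varepsilon\ll\theta\ll\tau\ll\beta\ll\delta,\xi,\eta,$$
put $\rho_2=\tau$, and let $\rho_1\to0$ slowly. Let $S$ be the set of blue vertices outside the rows. By (K3), (K4) and Lemma 2.1, we may add edges inside $S$ so that $8\beta n$ of its vertices are $8\beta$-open, and all are $\Omega(\varepsilon)$-sparse.

#### Giving the rows enough slots

Choose $\zeta_1\to0$ so slowly that $|S_2|=o(\zeta_1n)$ and $q\ge k_1-\zeta_1a$. Add dummy rows, which are cliques of order $k_1-1$, and fewer than $k_1$ isolated dummies, so that the firm rows and the dummies have $n$ vertices in total. With $G_2$ they form a grid-like pair. It is not a parity pair, because of the dummy rows.

Apply Lemma 4.4 and the red version of Claim 5.1 to this pair, in the order appropriate to the red type. The proof of that claim uses non-firm rows only when settling. So we may let the non-firm rows of $G_1$ take part in settling, although they are outside the pattern. Declare $k_1-f_i\le q$ arbitrary slots of each such row full.

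Tidy the slots, and delete the dummies and their cells. Let $M_0$ be the set of remaining cells, which we never change. Its vertices lie in $\bigcup A_i'$, so $|M_0|=o(n)$. Row $i$ has $D_i$ more unplaced vertices than vacant slots. From now on we settle only these slots, and a slot is no longer vacant while it holds a witness or a double.

#### Placing most of the sparse vertices

Call $z\in S$ *attached* if it has more than $\varepsilon^{1/4}a/5$ neighbours in rows. There are $O(\varepsilon^{3/4}n)$ attached vertices. Let $S'$ be the rest of $S$. At least $7\beta n$ vertices of $S'$ are $7\beta$-open in $S'$, and we call these *good*.

Set aside a typical set of $(\tau+o(1))n$ good vertices, and let $U$ be the rest of $S'$. For fixed $\gamma>0$, every vertex that is $\gamma$-open in $S'$ is $\gamma/2$-open in $U$. Let $U_1\subseteq U$ consist of $2\beta n$ good vertices, and let $U_2=U\setminus U_1$.

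Choose disjoint typical sets $W_1,W_2$ outside $B'$, of sizes $|U_k|+o(n)$. We require that they split the columns, the cores, the neighbourhoods, and the sets of neighbours not used by $M_0$. Apply Lemma 3.1 to $G_1,G_2$ with these blocks. Forbid the cells that clash with $M_0$, and use the loads as weights. By (7) and (8),.these are $\varepsilon^{1/4}$-light on $U$.

Each vertex of $U$ has $o(n)$ forbidden positions. So a vertex that is $\gamma$-open in $U$ has $\operatorname{rich}\ge\gamma\beta^4$.

At each position, $M_0$ blocks only $O(\varepsilon n)$ vertices of $U$. A position with at least $\beta b/2$ neighbours unused by $M_0$ therefore has $\operatorname{rich}\ge\beta^7$, through the vertices of $U_1$. Any other position has at least $\beta n$ unblocked vertices in $U\cap U'$, in every partial packing containing $M_0$.

Start a blue phase from $M_0\cup M$, with all its load active, and settle after each step. Place the following vertices one at a time, in this order:

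1. the unplaced exceptional vertices of $S'$;
2. the remaining unplaced vertices of $U_2$;
3. the attached vertices.

Each goes to an unblocked position in $W'$ that is a hole or holds a non-exceptional vertex of $U_1$ in its original place. That vertex becomes unplaced. We avoid columns that have already received $\varepsilon^{0.3}b$ of these vertices.

All placed row vertices lie in $A\cup A'$. By (2), (4) and (N3), vertices of the three groups therefore have at least $\varepsilon^{501}n$, $\varepsilon^2n$ and $\beta\varepsilon^{1/4}n/10$ unblocked positions, respectively. The numbers placed by the end of each group are at most $\varepsilon^{1000}n$, $2\varepsilon^{20}n$ and $O(\varepsilon^{3/4}n)$. The number of positions to be avoided is $O(\varepsilon^{-0.3})$ times the latter bound, so a choice always exists. By (7), each step adds load at most $1-0.9\xi$ to a slot, so settling is possible.

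Next place the blue doubles one at a time, each in a vacant slot and on two positions of $B_j'$. A double has at most $3\xi a$ placed neighbours, each adjacent to at most $2\tau b$ positions of $B'$. So at least $a/2$ columns are available. Using the one with fewest doubles puts $O(\varepsilon b)$ doubles in each column. Each row now has as many unplaced vertices as vacant slots.

#### Completing the packing

Put $z=1-|U|/n$, so that $z\ge\sum|R_i|/n+\tau-o(1)$. Let $F_j$ consist of the holes in $C_j\setminus(W_1\cup W_2)$ with external degree at most $\xi\tau b/2$. Then $|F_j|\ge zb-O(\varepsilon^{1/4}b)$, which exceeds the number of rows. The other conditions on $F_j$ follow from typicality. Vacant slots have load at most $3\theta$. So Lemma 4.3 places all remaining row vertices.

At most $2\tau n$ vertices are now unplaced, and all are good and non-exceptional. We finish with (R2) and (R3), never moving a cell of $M_0$. Every hole has $\varepsilon^{501}n$ choices. Every unplaced vertex and every non-exceptional hole has at least $\kappa\beta^8n$ choices.

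There are at most $6\tau n$ repairs. So all but $30\tau n$ positions of $W'$ keep their original occupant, which is $\beta$-sparse in $U$. Row vertices block $O(\varepsilon n^2)$ cells of $U\times V(G_2)$, and the other new cells block at most $30\tau n^2$. Since $\tau\ll\beta$, condition (6) holds throughout. The repairs complete the packing.

In all three cases the graphs pack. This contradiction proves Theorem 1.4. ∎

## 6 Concluding Remarks

We have shown that, for $k_1,k_2$ large and maximum degrees at most $(1+c)k_i$, packing is governed by a Reed-type local condition and a single parity obstruction. The proof gives no useful values for $c$ and $k_0$. In particular, it leaves finitely many cases of the Bollobás–Eldridge–Catlin conjecture open, and it says nothing about Theorem 1.2 for small $\Delta$.

We do not know whether Theorem 1.4 holds with $\eta=0$. Positivity of $\eta$ is used only to bound the number of doubles in (K2). It would also be interesting to know how far the condition $\Delta(G_i)\le(1+c)k_i$ can be relaxed. Removing it altogether would imply an asymptotic form of Reed's conjecture.

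Finally, returning to the setting of [2], one may ask whether the bound $1-1/\Delta$ of Theorem 1.2 transfers to subgraphs of $G(n,p)$, for connected graphs with enough vertices outside triangles.

## References

[1] M. Aigner and S. Brandt, Embedding arbitrary graphs of maximum degree two, *J. London Math. Soc.* 48 (1993), 39–51.

[2] P. Allen, J. Böttcher, Y. Kohayakawa and M. Neve, Local resilience for containment of bounded degree spanning subgraphs, arXiv:2609.14834.

[3] N. Alon and E. Fischer, 2-factors in dense graphs, *Discrete Math.* 152 (1996), 13–23.

[4] B. Bollobás and S. E. Eldridge, Packings of graphs and applications to computational complexity, *J. Combin. Theory Ser. B* 25 (1978), 105–124.

[5] R. L. Brooks, On colouring the nodes of a network, *Proc. Cambridge Philos. Soc.* 37 (1941), 194–197.

[6] P. A. Catlin, *Embedding subgraphs and coloring graphs under extremal degree conditions*, PhD thesis, Ohio State University, 1976.

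[7] B.-L. Chen, K.-W. Lih and P.-L. Wu, Equitable coloring and the maximum degree, *European J. Combin.* 15 (1994), 443–447.

[8] B. Csaba, On the Bollobás–Eldridge conjecture for bipartite graphs, *Combin. Probab. Comput.* 16 (2007), 661–691.

[9] B. Csaba, A. Shokoufandeh and E. Szemerédi, Proof of a conjecture of Bollobás and Eldridge for graphs of maximum degree three, *Combinatorica* 23 (2003), 35–72.

[10] P. Erdős and P. Tetali, Representations of integers as the sum of $k$ terms, *Random Structures Algorithms* 1 (1990), 245–261.

[11] L. Gan, J. Han and J. Hu, A parameterized algorithm for $K_r$-factors in graphs of high minimum degree, arXiv:2307.08056.

[12] A. Hajnal and E. Szemerédi, Proof of a conjecture of P. Erdős, in *Combinatorial Theory and its Applications II*, North-Holland, 1970, 601–623.

[13] D. G. Harris and A. Srinivasan, A constructive algorithm for the LLL on permutations, arXiv:1612.02663.

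[14] H. Kaul, A. Kostochka and G. Yu, On a graph packing conjecture by Bollobás, Eldridge and Catlin, *Combinatorica* 28 (2008), 469–485.

[15] H. A. Kierstead and A. V. Kostochka, An Ore-type theorem on equitable coloring, *J. Combin. Theory Ser. B* 98 (2008), 226–234.

[16] A. D. King, *Claw-free graphs and two conjectures on omega, Delta, and chi*, PhD thesis, McGill University, 2009.

[17] D. Kühn and D. Osthus, Embedding large subgraphs into dense graphs, in *Surveys in Combinatorics 2009*, Cambridge University Press, 137–167.

[18] J. Lin and H. Yang, Packing sufficiently large graphs with one bounded maximum degree, arXiv:2612.05794.

[19] L. Lu and L. Székely, Using Lovász Local Lemma in the space of random injections, *Electron. J. Combin.* 14 (2007), R63.

[20] M. Molloy and B. Reed, *Graph Colouring and the Probabilistic Method*, Springer, 2002.

[21] B. Reed, $\omega$, $\Delta$, and $\chi$, *J. Graph Theory* 27 (1998), 177–212.

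[22] V. Rödl, On a packing and covering problem, *European J. Combin.* 6 (1985), 69–78.

[23] N. Sauer and J. Spencer, Edge disjoint placement of graphs, *J. Combin. Theory Ser. B* 25 (1978), 295–302.

[24] A. Schrijver, *Combinatorial Optimization: Polyhedra and Efficiency*, Springer, 2003.
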